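\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tl}{tl}

\title{Approximation and hardness of the tree stretch of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem of finding a spanning tree of minimum stretch in an
unweighted $n$-vertex graph. Emek and Peleg [SODA'04] approximated it within
a factor $O(\log n)$, whereas hardness was known only for factors below $2$.
We close this gap up to a factor $\log\log n$. No constant factor is
achievable in polynomial time unless P = NP, and no factor
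$o(\log n/\log\log n)$ is achievable unless NP has subexponential
algorithms. This holds already for chordal graphs that have a tree
$5$-spanner. We prove the same lower bounds for additive tree spanners of
general graphs.

We also give a polynomial-time $O(\log n/\log\log n)$-approximation algorithm
for graphs of bounded tree-length. Hence the lower bound is tight for chordal
graphs, and for graphs having a tree $t$-spanner with any fixed $t\ge 5$.
Both results come from following two tree paths towards a root and asking
where they meet. A similar point of view appears in the rooted insize of
Chalopin, Chepoi, Dragan, Ducoffe, Mohammed, and Vax\`es.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Many network protocols run on a single spanning tree and pay for every detour
that this tree imposes. Examples are synchronizers \cite{PeUl} and the arrow
distributed directory \cite{DeHe,PeRe}. One therefore wants a spanning tree
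whose distances are as close as possible to those of the network. In this
paper we determine, up to a doubly logarithmic factor, how well the best such
tree can be approximated in polynomial time.

A spanning tree $T$ of a connected unweighted graph $G$ is a \emph{tree
$t$-spanner} if $d_T(x,y)\le t\cdot d_G(x,y)$ for all vertices $x,y$. The
\emph{tree stretch} $\sigma(G)$ is the least $t$ for which $G$ has a tree
$t$-spanner. Finding a tree that attains it is known as the \emph{minimum
max-stretch spanning tree} problem. Equivalently, one looks for a spanning
tree whose longest fundamental cycle is as short as possible.

\subsection*{Related work.}
Cai and Corneil \cite{CaCo} proved that deciding $\sigma(G)\le t$ is
polynomial for $t=2$ and NP-complete for every $t\ge 4$. The latter remains
true for chordal graphs \cite{BrDrLeLe}. Peleg and Reshef \cite{PeRe} excluded
approximation factors below $(1+\sqrt5)/2$, and this was raised to all factors
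below $2$; see \cite{Ga,LiWu}. We know of no stronger multiplicative lower
bound.

On the positive side, Emek and Peleg \cite{EmPe} found an
$O(\log n)$-approximation algorithm. Dragan and K\"ohler \cite{DrKo} obtained
the same factor by comparing $\sigma(G)$ with the tree-breadth of $G$, and
Bendele and Rautenbach \cite{BeRa} extended their bound to additive tree
spanners. This comparison cannot yield a better factor, because some chordal
graphs have $\sigma(G)=\Omega(\log n)$ \cite{DrKo}, although their
tree-breadth is $1$. It has remained open whether a constant factor is
possible, in general or for chordal graphs.

A related result concerns a different parameter. Chalopin et al.\
\cite{CCDDMV} fix a Breadth-First-Search tree $T$ with root $w$. For two
vertices $x,y$ they look at the ancestors $x_y,y_x$ situated at the level
where the two root paths would meet if $G$ were a tree. They show that the
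\emph{rooted insize} $\max_{x,y}d_G(x_y,y_x)$ approximates the Gromov
hyperbolicity of $G$ within a constant factor, whatever $T$ is. They also
show that minimizing the rooted insize over $w$ and $T$ is NP-hard. In that
reduction each clause picks a literal as its parent, and conflicting choices
keep two root paths apart.

\subsection*{Our contribution.}
A tree spanner requires more than \cite{CCDDMV} does: the two root paths must
actually meet. For a BFS-tree, the rooted insize measured in $T$ instead of
$G$ is, up to $1$, the additive error of $T$ (Lemma~\ref{lem:rooted}). Unlike
the rooted insize, this quantity can grow from one level to the next. We show
that such growth is hard to avoid, and we show to what extent it can be
avoided.

Our main result (Theorem~\ref{thm:hard}) is that $\sigma(G)$ has no constant
factor approximation unless P = NP, and no $o(\log n/\log\log n)$-approximation
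unless NP has subexponential algorithms. As in \cite{CCDDMV}, choices of
parents encode a truth assignment. We design a gadget in which a satisfying
assignment makes all relevant pairs of paths meet at once. If the formula is
unsatisfiable, a separation between two paths is handed down to some pair one
level deeper, and recursive gluing amplifies the gap. Gluing on edges in this
way is familiar from the chordal graphs without good tree spanners
\cite{KLMPW,DrKo}. What is new is that satisfiability switches the obstruction
off.

We complement this with an algorithm (Theorem~\ref{thm:alg}) whose factor is
$O(\tl(G)\log n/\log\log n)$, where $\tl(G)$ is the tree-length of $G$. It
starts from an arbitrary BFS-tree and repairs it locally, so that root paths
coming from a large branch of the graph meet. The distinction between large
and small branches is a $q$-ary version of the heavy-light argument
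\cite{SlTa}, and the repairs are found by color-coding \cite{AlYuZw}.

Thus, under the Exponential Time Hypothesis, the best polynomial-time factor
for chordal graphs is $\Theta(\log n/\log\log n)$. For graphs of unbounded
tree-length, a factor $\log\log n$ still separates our lower bound from the
algorithm of \cite{EmPe}.

\section{Tree stretch and its relatives}\label{sec:defs}

\subsection{Tree spanners}
Graphs $G=(V,E)$ are finite, connected and unweighted, with $n\ge2$ vertices
and distance $d=d_G$. Logarithms without a subscript are binary. The
\emph{stretch} and the \emph{surplus} of a spanning tree $T$ are
\[
\sigma(G,T)=\max_{xy\in E}d_T(x,y)\qquad\text{and}\qquad
\alpha(G,T)=\max_{x,y\in V}\big(d_T(x,y)-d(x,y)\big).
\]
Summing along shortest paths shows that $T$ is a tree $t$-spanner exactly when
$\sigma(G,T)\le t$. The minima over all $T$ are denoted by $\sigma(G)$ and
$\alpha(G)$. Clearly $\sigma(G)\le\alpha(G)+1$.

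The \emph{tree-length} $\tl(G)$ is the least $j$ such that $G$ has a
tree-decomposition in which any two vertices of a bag are at distance at most
$j$ in $G$ \cite{DoGa}. Chordal graphs have tree-length $1$. A chordal graph
stays chordal when we add a vertex whose neighbors form a clique.

\begin{proposition}\cite{DrKo}\label{prop:DK}
Every graph satisfies $\tl(G)\le\sigma(G)+1$. A spanning tree of stretch
$O(\tl(G)\log n)$ can be found in polynomial time.
\end{proposition}

These facts are stated in \cite{DrKo} for the tree-breadth, which lies between
$\tl(G)/2$ and $\tl(G)$.

\subsection{Rooted parameters}
Fix a basepoint $w$. The \emph{level} of a vertex $x$ is $\ell(x)=d(w,x)$, and
the \emph{Gromov product} of $x$ and $y$ is
$(x|y)_w=\frac12(\ell(x)+\ell(y)-d(x,y))$. By a \emph{BFS-tree} we mean any
spanning tree rooted at $w$ in which the parent of each $x\neq w$ has level
$\ell(x)-1$. Given such a tree, $x_y$ and $y_x$ denote the ancestors of $x$
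and $y$ of level $\lfloor(x|y)_w\rfloor$, as in \cite{CCDDMV}. Every vertex is
an ancestor of itself.

A \emph{cone of level $h$} is the vertex set $D$ of a connected component of
the subgraph induced by $\{x:\ell(x)\ge h\}$. Its \emph{base} is
$\{x\in D:\ell(x)=h\}$. Two cones are nested or disjoint. A cone contains all
BFS-ancestors of its vertices down to level $h$. An edge leaving $D$ joins the
base of $D$ to the base of the cone of level $h-1$ that contains $D$.

The bases of all cones partition $V$ and are called \emph{clusters}. This is
the layering partition of \cite{ChDr}. Let $\lambda_w(G)$ be the least positive
integer such that any two vertices of a cluster are at distance at most
$\lambda_w(G)$. It is computable in polynomial time.

\begin{proposition}\cite[Theorem 8]{DoGa}\label{prop:DG}
For every basepoint $w$, $\lambda_w(G)\le 3\tl(G)$.
\end{proposition}

\section{Auxiliary results}\label{sec:aux}

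The first lemma relates the surplus of a BFS-tree to the pairs $x_y,y_x$ and
gives a way to bound it by looking at edges only.

\begin{lemma}\label{lem:rooted}
Let $T$ be a BFS-tree and let $\theta=\max_{x,y}d_T(x_y,y_x)$. Then
$\theta\le\alpha(G,T)\le\theta+1$. If, for an integer $j\ge0$, the ends of
every edge $ab$ have a common ancestor of level at least
$\min\{\ell(a),\ell(b)\}-j$, then $\alpha(G,T)\le2j$.
\end{lemma}

\begin{proof}
Let $m$ be the level of the lowest common ancestor of $x$ and $y$. Then
\[
d_T(x,y)-d(x,y)=2\big((x|y)_w-m\big).
\]
In particular $m\le\lfloor(x|y)_w\rfloor$, so
$d_T(x_y,y_x)=2(\lfloor(x|y)_w\rfloor-m)$. The first assertion follows because
$2(x|y)_w$ is an integer.

For the second one, let $h$ be the smallest level on a shortest $(x,y)$-path.
Then $d(x,y)\ge\ell(x)+\ell(y)-2h$, that is, $(x|y)_w\le h$. Consecutive
vertices of the path have the same ancestor of level $\max\{h-j,0\}$, and
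hence so do $x$ and $y$. Thus $m\ge h-j$, and $d_T(x,y)-d(x,y)\le2j$.
\end{proof}

The next lemma is a routine use of color-coding. We rely on the following
fact \cite{AlYuZw}. For $s\le n$, one can construct in time
$2^{O(s)}n^{O(1)}$ a family of maps $V\to\{1,\dots,s\}$ such that every
$s$-element subset of $V$ is mapped injectively by one of them.

\begin{lemma}\label{lem:embed}
Let $H$ be a tree with $s$ vertices, and let a list $\Lambda(i)\subseteq V$ be
given for each vertex $i$ of $H$. In time $(2s)^{O(s)}n^{O(1)}$ one can find an
injective homomorphism $g:H\to G$ with $g(i)\in\Lambda(i)$ for all $i$, if one
exists.
\end{lemma}

\begin{proof}
Try every map $\chi$ of the family and every bijection
$\beta:V(H)\to\{1,\dots,s\}$, and replace $\Lambda(i)$ by
$\Lambda(i)\cap\chi^{-1}(\beta(i))$. A given solution survives for some choice
of $\chi$ and $\beta$. The new lists are disjoint, so every homomorphism
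respecting them is injective. To find one, root $H$ and work upwards from the
leaves. Keep a vertex in the list of $i$ only if it has a neighbor in the list
of every child of $i$. A homomorphism exists exactly when the list of the root
stays nonempty, and it can then be read off from the root downwards.
\end{proof}

A formula in conjunctive normal form is \emph{monotone} if each clause is
\emph{positive} (no variable is negated) or \emph{negative} (all variables
are negated). We assume that clauses are nonempty, and we regard a clause as a
set of variables with a sign. The \emph{size} of a formula is its number of
variables plus its number of clauses. The following reduction is standard;
see \cite{Go}.

\begin{lemma}\label{lem:mono}
A \textsc{3-Sat} formula with $\nu$ variables can be transformed in polynomial
time into an equisatisfiable monotone formula of size $O(\nu^3)$.
\end{lemma}

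\begin{proof}
Remove repeated clauses. For each variable $x$ introduce a variable $x'$,
replace the literal $\overline x$ by $x'$ everywhere, and then add the clauses
$x\vee x'$ and $\overline x\vee\overline{x'}$.
\end{proof}

We use the Exponential Time Hypothesis (ETH) \cite{ImPa} in the form that
\textsc{3-Sat} cannot be solved in time $2^{o(\nu)}$.

\section{Approximation in graphs of small tree-length}\label{sec:alg}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:alg}
Let $G$ be a graph with $n$ vertices, let $w$ be a basepoint, and let
$\lambda=\lambda_w(G)$.
\begin{enumerate}[(1)]
\item Given integers $t\ge1$ and $q\ge2$, put $s=8q\lambda t^2$. In time
$s^{O(s)}n^{O(1)}$ one can either conclude that $\sigma(G)>t$ or construct a
spanning tree of stretch at most $39\lambda t(2+\log_qn)$.
\item In polynomial time one can construct a spanning tree whose stretch is
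within a factor $O(\tl(G)\log n/\log\log n)$ of $\sigma(G)$.
\end{enumerate}
\end{theorem}

\subsection{Construction of the tree}
Fix a BFS-tree $B$ rooted at $w$ and put $r=\lambda t$. Let $D$ be a cone
whose level $h$ is a multiple of $9r$. The \emph{slab} of $D$ is
$\{v\in D:\ell(v)<h+9r\}$. The slabs partition $V$, and we treat them
independently of one another.

Let $C$ be the base of $D$. A cone $D'\subseteq D$ of level $h+6r$ is
\emph{heavy} if $|D'|>|D|/q$. There are fewer than $q$ heavy cones. For each
of them, choose a vertex in its base and take the path of $B$ from this vertex
to its ancestor in $C$. Let $Z$ be the set of all vertices of these paths. If
no cone is heavy, let $Z$ consist of one vertex of $C$.

A \emph{frame} for $D$ is a tree $F$ that is a subgraph of $G$, contains $Z$,
and satisfies:
\begin{enumerate}
\item[(F1)] $d_F(a,z)\le t\cdot d(a,z)$ for all $a\in V(F)$ and $z\in Z$;
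\item[(F2)] $d_F(a,Z)\le r$ for all $a\in V(F)$.
\end{enumerate}
A frame is allowed to leave $D$.

\begin{lemma}\label{lem:frame}
In time $s^{O(s)}n^{O(1)}$ one can find a frame for $D$ or conclude that
$\sigma(G)>t$.
\end{lemma}

\begin{proof}
Suppose that $T^*$ is a tree $t$-spanner, and fix $z_0\in Z\cap C$. Take the
paths of $T^*$ that join consecutive vertices of the chosen paths of $B$.
There are at most $6rq$ of them, each of length at most $t\le r$. Add the
paths of $T^*$ from $z_0$ to the other vertices of $Z\cap C$. There are at
most $q$ of these, each of length at most $\lambda t=r$. Together with $z_0$,
all these paths form a subtree of $T^*$ that contains $Z$ and satisfies (F1)
and (F2). It has at most $6rqt+qr+1\le s$ vertices.

It remains to search for a frame with at most $s$ vertices. Enumerate all
trees $H$ with at most $s$ vertices and all injections $\iota:Z\to V(H)$ such
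that every vertex of $H$ is within distance $r$ of $\iota(Z)$. There are
$s^{O(s)}$ choices. Put
\[
\Lambda(i)=\{a\in V: d_H(i,\iota(z))\le t\cdot d(a,z)\text{ for all }z\in Z\},
\]
and for $z\in Z$ intersect $\Lambda(\iota(z))$ with $\{z\}$. The images of the
injective homomorphisms respecting these lists are exactly the frames with at
most $s$ vertices. Now apply Lemma~\ref{lem:embed}.
\end{proof}

Assume from now on that a frame has been found for every slab. For the frame
$F$ of $D$, put
\[
A=C\cup(V(F)\cap D)\qquad\text{and}\qquad
\varphi(v)=d_F(v,C\cap V(F))\quad\text{for }v\in V(F).
\]
Each vertex $v\ne w$ of the slab of $D$ receives a parent $\pi(v)$ as follows.
\begin{enumerate}[(a)]
\item If $v\in A\setminus C$, then $\pi(v)$ is a neighbor of $v$ in $F$ with
$\varphi(\pi(v))=\varphi(v)-1$.
\item If $1\le d(v,A)\le\lambda$, then $\pi(v)$ is a neighbor of $v$ in $G$
with $d(\pi(v),A)=d(v,A)-1$.
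\item If $v\in C$ or $d(v,A)>\lambda$, then $\pi(v)$ is the parent of $v$ in
$B$.
\end{enumerate}

By (F2), the vertices of $A$ have level at most $h+7r$. So every vertex of $D$
within distance $\lambda$ of $A$ belongs to the slab. Moreover, all neighbors
of a vertex of $D\setminus C$ lie in $D$. Hence, when we iterate $\pi$ from a
vertex of the slab, we use the rules (c), (b), (a) in this order, each zero or
more times, and stay in the slab until we arrive in $C$. If $h>0$, the next
step leads to level $h-1$. Consequently the edges $v\pi(v)$, over all slabs,
form a spanning tree $T$ of $G$ rooted at $w$. This tree is the output of the
algorithm.

\subsection{Following two root paths}
We keep the notation $D,h,C,Z,F,A$. For $v\in D$, let $P(v)$ be the base of
the smallest cone that contains $v$ and meets $Z$. The set $Z$ is closed under
taking $B$-ancestors down to level $h$, so $P(v)$ meets $Z$. Choose
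$z(v)\in P(v)\cap Z$ in a way that depends only on $P(v)$.

If $v\notin P(v)$, let $D_v$ be the cone containing $v$ whose level exceeds
that of $P(v)$ by one. If $v\in P(v)$, let $D_v=\varnothing$. The set $D_v$ is
disjoint from $Z\cup C$, and
\begin{equation}\label{eq:sep}
\text{every path from a vertex of $D_v\cup P(v)$ to a vertex outside $D_v$
meets $P(v)$.}
\end{equation}
For $v$ in the slab, let $a(v)$ be the first vertex of $A$ on the path of $T$
from $v$ to $w$.

\begin{lemma}\label{lem:entry}
For every vertex $v$ of the slab, $d_T(v,a(v))\le10r-1$. If $a(v)\in V(F)$,
then $d_F(a(v),z(v))\le2r$. If $a(v)\in C$, then $\varphi(z(v))\le2r$.
\end{lemma}

\begin{proof}
Write $a=a(v)$ and $z=z(v)$. Let $v'$ be the first vertex on the path of $T$
from $v$ to $w$ with $d(v',A)\le\lambda$. Up to $v'$ this path follows $B$,
for at most $9r-1$ steps. It then reaches $a$ in at most $\lambda\le r$
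further steps. This proves the first assertion. The $B$-ancestor of $v$ in
$P(v)$ is within distance $\lambda$ of $z\in A$, so $v'\in D_v\cup P(v)$.

Suppose first that $a\notin D_v$. By \eqref{eq:sep}, the path from $v'$ to $a$
meets $P(v)$, and therefore $d(a,z)\le2\lambda$. If $a\in V(F)$, then (F1)
gives $d_F(a,z)\le2r$. If $a\in C$, then $\ell(z)\le h+2\lambda$. The
$B$-ancestor of $z$ in $C$ belongs to $Z$ and is within distance $2\lambda$ of
$z$, so (F1) gives $\varphi(z)\le2r$.

Suppose now that $a\in D_v$. Then $a\in V(F)\setminus C$. By (F2), the tree
$F$ contains a path of length at most $r$ from $a$ to $Z$. By \eqref{eq:sep},
this path has a vertex $b\in P(v)$. Since $d(b,z)\le\lambda$, we get
$d_F(a,z)\le d_F(a,b)+d_F(b,z)\le2r$ from (F1).
\end{proof}

The next lemma says that two nearby root paths either meet inside the slab or
both leave it quickly.

\begin{lemma}\label{lem:meet}
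Let $x,y$ be vertices of the slab of $D$ that are adjacent or belong to the
same cluster. Then at least one of the following holds:
\begin{enumerate}[(i)]
\item $d_T(x,y)\le28r$;
\item the paths of $T$ from $x$ and from $y$ to $w$ both reach $C$ within
$19r-1$ steps.
\end{enumerate}
If $x$ belongs to a heavy cone, then {\rm(i)} holds.
\end{lemma}

\begin{proof}
We first check that $d(z(x),z(y))\le2\lambda$. Vertices of the same cluster
lie in the same cones, so for them $z(x)=z(y)$. Otherwise $x$ and $y$ are
adjacent and have different levels, say $\ell(y)=\ell(x)+1$. The only cone
that contains just one of them is the cone of level $\ell(y)$ containing $y$.
So if $P(x)\ne P(y)$, then $P(y)$ and $P(x)$ are the clusters of $y$ and of
$x$. In this case $P(x)$ contains the $B$-parent of $z(y)$, and
$d(z(x),z(y))\le\lambda+1\le2\lambda$.

Put $z=z(x)$. By (F1), $d_F(z,z(y))\le2r$. Let $W$ be the ball of radius $4r$
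around $z$ in the tree $F$. By Lemma~\ref{lem:entry}, each of $a(x),a(y)$
belongs to $C$ or to $W$.

\smallskip
\emph{Case 1: $\varphi(z)\le5r$.} Then $\varphi\le9r$ on $W$. By rule (a),
the root paths of $a(x)$ and $a(y)$ reach $C$ within $9r$ steps. Together with
Lemma~\ref{lem:entry}, this gives (ii).

\smallskip
\emph{Case 2: $\varphi(z)>5r$.} Then $\varphi(z(y))>3r$. By
Lemma~\ref{lem:entry}, neither $a(x)$ nor $a(y)$ is in $C$, so both are in
$W$. We have $\varphi>r$ on $W$. In particular, $W$ is a connected set that
contains $z$ and avoids $C$, whence $W\subseteq A\setminus C$.

Root $F$ at a vertex $z_0\in Z\cap C$. By (F1), every vertex of $C\cap V(F)$
has depth at most $r$ in $F$. So every ancestor in $F$ of such a vertex has
$\varphi\le r$. It follows that no vertex $v\in W$ has a descendant in $F$
that lies in $C$. Rule (a) therefore chooses as $\pi(v)$ the parent of $v$ in
$F$. Thus all edges of $F$ inside $W$ are edges of $T$, and
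$d_T(a(x),a(y))\le8r$. Together with Lemma~\ref{lem:entry}, this gives (i).

\smallskip
Finally, if $x$ lies in a heavy cone, then $P(x)$ is the base of that cone.
Hence $\varphi(z)\ge d(z,C)=6r$, and we are in Case 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
\emph{To (1):} There are at most $n$ slabs, so the running time follows from
Lemma~\ref{lem:frame}. Let $xy$ be an edge with $\ell(x)\le\ell(y)$. If $x$ and
$y$ lie in the same slab, put $(x_1,y_1)=(x,y)$. Otherwise $\ell(y)=\ell(x)+1$
is a multiple of $9r$, and we put $(x_1,y_1)=(x,\pi(y))$. These two vertices
have the same level and are both adjacent to $y$, so they lie in one cluster.

We proceed in rounds. In round $i$ we apply Lemma~\ref{lem:meet} to $x_i,y_i$
and to the cone $D_i$ whose slab contains them. If (i) holds, we stop.
Otherwise, we follow the two root paths to the base of $D_i$. If this base is
$\{w\}$, the paths have met and we stop. If not, we make one more step on each
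path and call the resulting vertices $x_{i+1},y_{i+1}$. They have the same
level and both have a neighbor in $D_i$, so they lie in one cluster. Each
round contributes at most $38r$ to the bound on $d_T(x,y)$.

Let $i\ge2$, and let $h$ be the level of $D_i$. Then $x_i$ has level $h+9r-1$,
and the cone $D'$ of level $h+6r$ containing $x_i$ also contains $D_{i-1}$. If
round $i$ is not the last one, then $D'$ is not heavy, so
$|D_i|\ge q|D'|\ge q|D_{i-1}|$. Hence there are at most $2+\log_qn$ rounds,
and
\[
d_T(x,y)\le1+38r(2+\log_qn)\le39\lambda t(2+\log_qn).
\]

\emph{To (2):} We may assume that $n$ is large. Compute the tree of
Proposition~\ref{prop:DK}. If $\lambda\le\log\log n$, also run (1) with
$q=\lceil\sqrt{\log n}\,\rceil$ for every $t\le\log\log n$. Return the best
tree found. Since $s\log s=O(\log n)$, the running time is polynomial.

If both $\lambda$ and $\sigma(G)$ are at most $\log\log n$, the run with
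$t=\sigma(G)$ achieves the factor $O(\lambda\log n/\log\log n)$, and
$\lambda\le3\tl(G)$ by Proposition~\ref{prop:DG}. If $\sigma(G)>\log\log n$,
the first tree has the required factor, because its stretch is
$O(\tl(G)\log n)$. If $\lambda>\log\log n$, then $\tl(G)>\frac13\log\log n$,
and the factor $O(\log n)$ of the first tree again suffices.
\end{proof}

Since $\tl(G)\le\sigma(G)+1$, we obtain the following consequence.

\begin{corollary}\label{cor:fixed}
In a graph that has a tree $t$-spanner, a spanning tree of stretch
$O(t^2\log n/\log\log n)$ can be found in polynomial time.
\end{corollary}

\section{Approximating the tree stretch is hard}\label{sec:hard}

We now prove the main result of the paper.

\begin{theorem}\label{thm:hard}
Consider polynomial-time approximation algorithms for the tree stretch
$\sigma(G)$ of $n$-vertex chordal graphs.
\begin{enumerate}[(1)]
\item No constant factor is achievable unless $\mathrm{P}=\mathrm{NP}$. More
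precisely, for every $k\ge5$ it is NP-hard to distinguish $\sigma(G)\le5$ from
$\sigma(G)>k$.
\item For $0<\varepsilon<1$, the factor $(\log n)^{1-\varepsilon}$ is not
achievable unless
$\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$.
\item No factor $o(\log n/\log\log n)$ is achievable unless
$\mathrm{NP}\subseteq\bigcap_{\varepsilon>0}\mathrm{DTIME}(2^{n^\varepsilon})$.
Under ETH, there is a constant $c>0$ such that the factor
$c\log n/\log\log n$ is not achievable.
\end{enumerate}
The same factors are excluded, under the same assumptions, for the minimum
surplus $\alpha(G)$ of general graphs.
\end{theorem}

All assertions follow from one reduction, in which the gap $k$ is a free
parameter.

\begin{proposition}\label{prop:red}
Given a monotone formula $\Phi$ of size $N$ and an integer $k\ge2$, one can
construct in time $(Nk)^{O(k)}$ a chordal graph $G$ and a graph $G'$ with the
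following properties.
\begin{enumerate}[(1)]
\item If $\Phi$ is satisfiable, then $\sigma(G)\le5$, and $G'$ has a BFS-tree
of surplus at most $6$.
\item If $\Phi$ is unsatisfiable, then $\sigma(G)>k$ and $\sigma(G')>k$. In
particular, $\alpha(G')\ge k$.
\end{enumerate}
\end{proposition}

\subsection{The gadgets}
Let $X$ be the set of variables of $\Phi$. We define two gadgets $\Gamma$ and
$\Gamma'$. Each contains a clique on $X\cup\{u,v\}$, where $u,v$ are two
further vertices called the \emph{poles}. For a clause $K$, put $p_K=u$ if $K$
is positive and $p_K=v$ if $K$ is negative. For every clause $K$ we add the
following, using separate new vertices for different clauses.
\begin{itemize}
\item In $\Gamma$: new vertices $c_1,\dots,c_k$ and the path
$c_0c_1\cdots c_k$, where $c_0=p_K$.
\item In $\Gamma'$: a path $c_{-k}\cdots c_0\cdots c_k$ of new vertices and,
for each $i\le0$, a new vertex $b_i$ adjacent to $c_i$ and to $p_K$.
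\item In both gadgets: all edges between $\{c_1,\dots,c_k\}$ and the variables
of $K$.
\end{itemize}
The edges $c_{i-1}c_i$ of all these paths are \emph{marked}.

To construct $G$, start with a triangle, whose three edges are the marked
edges of \emph{generation} $0$. For $j=0,\dots,k-1$, glue a new copy of
$\Gamma$ on each marked edge of generation $j$, by identifying that edge with
the edge $uv$ in either orientation. The marked edges of these copies form
generation $j+1$. The graph $G'$ is constructed in the same way from
$\Gamma'$, and it has one more vertex $w$, adjacent to the three vertices of
the initial triangle.

A gadget has $O(Nk)$ vertices and $O(Nk)$ marked edges, which gives the bound
on the construction time. The graph $G$ is chordal. Indeed, a copy of $\Gamma$
can be glued by adding the variables one at a time and then the vertices
$c_1,\dots,c_k$ of each clause in order. When a vertex is added, its neighbors
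form a clique; for $c_i$ this clique is $K\cup\{c_{i-1}\}$.

\subsection{Satisfiable formulas}
Fix a satisfying assignment, and for each clause $K$ fix a variable $x_K\in K$
whose value satisfies $K$. We grow a spanning tree generation by generation.
In every copy of a gadget,
\begin{itemize}
\item the true variables are attached to $u$ and the false ones to $v$;
\item the vertices $c_1,\dots,c_k$ of a clause $K$ are attached to $x_K$;
\item in $\Gamma'$, for $i\le0$, the vertex $b_i$ is attached to $p_K$ and
$c_i$ is attached to $b_i$.
\end{itemize}
By the choice of $x_K$, this variable is attached to $p_K$.

\begin{lemma}\label{lem:yes1}
If $\Phi$ is satisfiable, then $\sigma(G)\le5$.
\end{lemma}

\begin{proof}
Start with two edges of the triangle and grow a tree $T$ as above. In any
copy of $\Gamma$, all the vertices $c_0,\dots,c_k$ of a clause $K$ are
neighbors of $x_K$ in $T$. So the ends of every marked edge, of any
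generation, are at distance at most $2$ in $T$. In particular $d_T(u,v)\le2$
in every copy. Hence any two vertices of $X\cup\{u,v\}$ are at distance at
most $4$ in $T$. The remaining edges have the form $c_ix$ with $i\ge1$ and
$x\in K$, and for them $d_T(c_i,x)\le1+d_T(x_K,x)\le5$.
\end{proof}

\begin{lemma}\label{lem:yes2}
If $\Phi$ is satisfiable, then $G'$ has a BFS-tree of surplus at most $6$.
\end{lemma}

\begin{proof}
Start with the three edges at $w$ and grow a tree $T$ as above. By induction,
the two poles of a copy of $\Gamma'$ have the same depth $h$ in $T$. Its
variables and its vertices $b_i$ then have depth $h+1$, and its vertices $c_i$
have depth $h+2$. So the depths of adjacent vertices of $G'$ differ by at most
$1$, and $T$ is a BFS-tree rooted at $w$.

All the vertices $c_i$ of a clause $K$ are grandchildren of $p_K$. Hence the
ends of a marked edge of level $h$ have a common ancestor of level at least
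$h-2$, and this is also true in generation $0$. Every unmarked edge not
incident to $w$ belongs to a copy of $\Gamma'$, whose poles have some level
$h$. It has an end of level at most $h+1$, and both its ends descend from the
poles. So they have a common ancestor of level at least $h-2$. Thus
Lemma~\ref{lem:rooted} applies with $j=3$.
\end{proof}

\subsection{Unsatisfiable formulas}
We treat $G$ and $G'$ together. Let $T$ be an arbitrary spanning tree of one
of them.

The \emph{flap} $G_e$ of a marked edge $e$ is the subgraph consisting of $e$,
the gadget glued on $e$, the gadgets glued on the marked edges of that gadget,
and so on. The ends $u,v$ of $e$ are the only vertices of $G_e$ that are
incident to edges outside $G_e$. Let $T_e$ be the spanning forest of $G_e$
formed by the edges of $T$ in $G_e$. We say that $e$ is \emph{broken} if $u$
and $v$ lie in different components of $T_e$.

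Suppose that $e$ is broken. Every vertex of $G_e$ is joined in $T_e$ to $u$ or
to $v$, as we see by following its path in $T$ towards $u$ until it first
meets $\{u,v\}$. So $T_e$ has exactly two components, $T_u\ni u$ and
$T_v\ni v$. The path of $T$ from $u$ to $v$ contains no other vertex of $G_e$,
since otherwise it would lie entirely in $T_e$. Therefore
\begin{equation}\label{eq:sum}
d_T(a,b)=d_T(a,u)+d_T(u,v)+d_T(v,b)\qquad\text{for all }a\in T_u,\ b\in T_v.
\end{equation}

\begin{lemma}\label{lem:step}
Suppose that $\Phi$ is unsatisfiable and that $T$ has stretch at most $k$. If
$e=uv$ is a broken edge of generation $j<k$, then there is a broken edge
$u'v'$ of generation $j+1$ with $d_T(u',v')\ge d_T(u,v)+1$.
\end{lemma}

\begin{proof}
Consider the gadget glued on $e$. Declare a variable true if it lies in $T_u$
and false if it lies in $T_v$. This assignment violates some clause $K$. We
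may assume that $K$ is positive, as the negative case is obtained by
exchanging $u$ and $v$. Thus $p_K=u$, and all variables of $K$ lie in $T_v$.
We show that the marked path of $K$ has one end in each component.

First, $c_k\in T_v$. Otherwise the path of $T$ from $c_k$ to $u$ lies in
$T_u$, and so it avoids $K$. Any path from $c_k$ to $u$ that avoids $K$ passes
through all of $c_{k-1},\dots,c_0$, because the flap of $c_{i-1}c_i$ is
attached only at $c_{i-1}$ and $c_i$. Hence $d_T(c_k,u)\ge k$. For $x\in K$,
equation \eqref{eq:sum} then gives $d_T(c_k,x)>k$. This is impossible, since
$c_kx$ is an edge.

Second, the other end of the path lies in $T_u$. In $\Gamma$ this end is $u$
itself. In $\Gamma'$, suppose that $c_{-k}\in T_v$. Then one of the edges
$ub_{-k}$ and $b_{-k}c_{-k}$ joins a vertex $a\in T_u$ to a vertex $b\in T_v$
with $b\in\{b_{-k},c_{-k}\}$. The path of $T$ from $b$ to $v$ avoids $u$, so
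it passes through all of $c_{-k},\dots,c_0$. Hence $d_T(b,v)\ge k$, and
\eqref{eq:sum} gives $d_T(a,b)>k$, which is again impossible.

Consequently some marked edge $u'v'$ of this path has $u'\in T_u$ and
$v'\in T_v$. Its flap is contained in $G_e$, so it is broken. Since $v'\ne v$,
the required inequality follows from \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:red}]
Assertion (1) is given by Lemmas~\ref{lem:yes1} and~\ref{lem:yes2}. For (2),
suppose that $\Phi$ is unsatisfiable and that $T$ is a spanning tree of $G$ or
$G'$ of stretch at most $k$. Any two of the three flaps of generation $0$
share only a vertex of the triangle. If none of the three edges were broken,
$T$ would contain a cycle. So one of them is broken. Applying
Lemma~\ref{lem:step} $k$ times, we reach an edge whose ends are at distance at
least $k+1$ in $T$, a contradiction.
\end{proof}

\subsection{The lower bounds}

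\begin{proof}[Proof of Theorem~\ref{thm:hard}]
There is a constant $\gamma\ge1$ such that, for $2\le k\le N$, the graphs of
Proposition~\ref{prop:red} have $n$ vertices with
\[
k\le n\qquad\text{and}\qquad\log n\le\gamma k\log N.
\]
An approximation of $\sigma(G)$ or of $\alpha(G')$ within a factor $k/7$
decides whether $\Phi$ is satisfiable. If it runs in polynomial time, the
whole procedure takes time $2^{O(k\log N)}$. By Lemma~\ref{lem:mono}, it
remains only to choose $k$. Throughout, $N$ is large.

\emph{To (1):} Take $k$ constant. The reduction is then polynomial.

\emph{To (2):} Take $k=\lceil(\log N)^{1/\varepsilon}\rceil$. Then
$\log n\le\gamma k^{1+\varepsilon}$, so
$(\log n)^{1-\varepsilon}\le\gamma k^{1-\varepsilon^2}\le k/7$. The running
time is quasi-polynomial in $N$.

\emph{To (3):} Fix $0<\varepsilon<1$ and take $k=\lceil N^\varepsilon\rceil$.
The function $x/\log x$ is increasing for $x\ge3$, so
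\[
\frac{\log n}{\log\log n}\le\frac{\gamma k\log N}{\log(\gamma k\log N)}
\le\frac{\gamma k}{\varepsilon}.
\]
Hence an algorithm with factor
$\frac{\varepsilon}{7\gamma}\log n/\log\log n$ decides satisfiability in time
$2^{O(N^\varepsilon\log N)}$. An algorithm with factor
$o(\log n/\log\log n)$ does so for every $\varepsilon$, which proves the first
statement. For the second, take $\varepsilon=1/4$. Since $N=O(\nu^3)$, the
running time is $2^{o(\nu)}$.
\end{proof}

The proof uses the approximation guarantee only on graphs with
$\sigma(G)\le5$, provided that the algorithm outputs a tree whose stretch we
can then check. Combining the two theorems gives the following tight bounds.

\begin{corollary}\label{cor:tight}
Assume ETH.
\begin{enumerate}[(1)]
\item For every fixed $j\ge1$, the best polynomial-time approximation factor
for the tree stretch of graphs of tree-length at most $j$ is
$\Theta(\log n/\log\log n)$. The same holds for chordal graphs.
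\item For every fixed $t\ge5$, the best stretch that can be guaranteed in
polynomial time for graphs having a tree $t$-spanner is
$\Theta(\log n/\log\log n)$.
\item For every fixed integer $p\ge1$, the tree stretch of chordal graphs can
be approximated within a factor $O(p)$ in time $2^{O(n^{1/p})}$. It cannot be
approximated within a factor $p$ in time $2^{O(n^{c/p})}$, where $c>0$ is an
absolute constant.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertions (1) and (2) follow from Theorem~\ref{thm:alg}(2),
Corollary~\ref{cor:fixed}, and Theorem~\ref{thm:hard}(3) with the observation
above. For the algorithm in (3), chordal graphs have $\lambda_w(G)\le3$ and
$\sigma(G)=O(\log n)$. Apply Theorem~\ref{thm:alg}(1) with
$q=\lceil n^{1/(2p)}\rceil$ to $t=1,2,\dots$ until a tree is returned. Then
$t\le\sigma(G)$, $\log_qn\le2p$, and $s\log s=O(n^{1/p})$. For the lower bound,
apply Proposition~\ref{prop:red} with $k=7p$. Then $n\le N^{7\gamma p}$, so
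for $c=1/(28\gamma)$ we have $n^{c/p}\le N^{1/4}=o(\nu)$.
\end{proof}

\begin{remark}
By \cite{CCDDMV}, all BFS-trees of a graph have the same rooted insize up to
a constant factor and an additive constant. So the minimum rooted insize,
although NP-hard to compute, is approximated by an arbitrary BFS-tree.
Lemma~\ref{lem:rooted} and Proposition~\ref{prop:red} show that the situation
changes when $d(x_y,y_x)$ is replaced by $d_T(x_y,y_x)$. For the graph $G'$,
the minimum of this variant over all basepoints and BFS-trees is at most $6$
if $\Phi$ is satisfiable, and at least $k-1$ otherwise.
\end{remark}

\end{document}
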